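\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\Ht}{\widetilde{H}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem*{result}{Main Results}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[Generic Galois covers of the line]{Generic Galois covers of the line
and the Kodaira dimension of Hurwitz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
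We determine the place, in the birational classification, of the components of
the Hurwitz space that contain almost all $G$-covers of $\PP^1$ with many
unordered branch points. For all but finitely many nonabelian finite groups
$G$, such a component is fibered in rational varieties over a
positive-dimensional variety of general type, and it is itself of general type
when $G$ has trivial center. Thus the generic $G$-cover can be parametrized
only when $G$ is abelian or belongs to a finite list.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We begin with the classical description of the Galois covers of the complex
projective line. Let $G$ be a finite group. By Riemann's Existence Theorem,
connected $G$-covers of $\PP^1$ with $b$ given branch points correspond to
tuples of nontrivial elements with
\begin{equation}\label{eq:RET}
g_1g_2\cdots g_b=1,\qquad \langle g_1,\dots,g_b\rangle=G,
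\end{equation}
taken up to simultaneous conjugation. Letting the unordered set of branch points
vary, modulo $\mathrm{PGL}_2$, gives the \emph{Hurwitz space} $\mathcal H_b(G)$,
of dimension $b-3$. The number $n_c$ of entries lying in a conjugacy class $c$
is constant on each component.

When $G$ is abelian, Kummer theory writes a cover in terms of one polynomial of
degree $n_c$ for each $c$. Their coefficients are free parameters, so every
component is unirational. Simply branched covers with group $S_3$, $S_4$ or
$S_5$ can also be written with free parameters \cite{AC}, and arithmetic versions
of these parametrizations underlie the counting of number fields of small degree
\cite{WY,Bh}.

It is a long-standing problem to decide for which groups such a parametrization
exists and, more precisely, to find the Kodaira dimension of Hurwitz spaces. The
problem bears on inverse Galois theory, where regular realizations of $G$ give
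rational points of $\mathcal H_b(G)$ \cite{FV,De}. In this paper we solve it for
the generic $G$-cover with many branch points, for all finite groups with
finitely many exceptions.

\subsection*{Relation to the results of \cite{FM} and \cite{DP}}

Earlier work concentrates on $G=S_d$ with simple branching. Farkas and Mullane
\cite{FM} prove that the canonical class of the stack of admissible covers is big
when the branch points are \emph{ordered}, and they point out that no equally
uniform statement holds when they are unordered. In the unordered case,
unirationality is known for $d\le5$ and for some further pairs of degree and
genus \cite{Ge}. Results of general type come from the map to the moduli space of
curves and require the degree to be comparable to the genus \cite{Fa,FM}.
Deopurkar and Patel \cite{DP} list the birational classification among the basic
open questions about Hurwitz spaces, and construct effective divisors with it in
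view. Our results concern unordered branch points, an arbitrary fixed group, and
an unbounded number of branch points.

\subsection*{Overview of background and results}

Let $G$ be nonabelian, with center $Z$, and put $\Gamma=G\setminus Z$. A branch
point with central monodromy moves freely, with no effect on the rest of the
tuple. It is therefore enough to study tuples in $\Gamma$ whose product lies in
$Z$. Their braid orbits again define finite covers of $M_{0,b}/S_b$, which we
call \emph{Hurwitz varieties}. We say that the type $(n_c)$ of such a tuple is
\emph{balanced} if
\begin{equation}\label{eq:balanced}
\frac12\,\frac{|c|}{|\Gamma|}\le\frac{n_c}{b}\le 2\,\frac{|c|}{|\Gamma|}
\qquad\text{for every class } c\subset\Gamma .
\end{equation}
By the law of large numbers, almost all long tuples are balanced.

\begin{result}
For all but finitely many nonabelian finite groups $G$, every Hurwitz variety of
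balanced type with sufficiently many branch points is of general type
(Theorem~\ref{thm:main}).

For these groups, the proportion of $G$-covers with $b$ given branch points that
lie on a unirational, or even rationally connected, component of
$\mathcal H_b(G)$ tends to $0$ as $b\to\infty$. If $G$ has trivial center, the
proportion that lie on a component of general type tends to $1$
(Corollary~\ref{cor:main}).
\end{result}

The theorem applies equally to simple, solvable and nilpotent groups, and its
proof does not use the classification of finite simple groups.

The canonical class is a combination of boundary divisors. It fails to be
positive where two branch points with commuting monodromy collide, and most
seriously where the two monodromies are equal. We subtract pseudo-effective
classes that are still more negative there. For conjugacy classes occupying a
small fraction of $G$, these come from the Hodge index theorem, applied to
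ramification divisors with coefficients in a representation of $G$. For the
other classes we count sections, as Tai did on the moduli space of abelian
varieties \cite{Tai}. One count is not enough, since the conditions outnumber the
sections, so we iterate it through the boundary strata. The singularities are
treated by a form of the Reid--Tai age estimate \cite{Tai,HM}.

\subsection*{Structure of the paper}

Section~\ref{sec:groups} contains the group theory. In Section~\ref{sec:div} we
describe the boundary of a Hurwitz variety, derive the inequality given by the
Hodge index theorem, and prove a criterion for general type.
Section~\ref{sec:main} contains the count of sections, followed by the Main
Theorem, its consequences and its proof.

\subsection*{Future directions for research}

We do not determine the exceptional groups. There is at least one, namely $S_3$
(Remark~\ref{rem:S3}), and the bound that our proof gives for their orders is
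enormous. We also say nothing about very unbalanced types, such as simple
branching. Both questions seem to need further effective divisors.

\section{Groups, braid orbits, and systems of charges}\label{sec:groups}

\subsection{Groups and tuples}

Throughout, $G$ is a nonabelian finite group, $\Gb=G/Z$, and $Z(g)$ is the
centralizer of $g$. A \emph{class} is a conjugacy class. For a class $c$ put
$f_c(g)=|c\cap Z(g)|$. This is the character of a transitive action, so its
average is $1$, and
\begin{equation}\label{eq:markov}
|\{g\in G: f_c(g)\ge k\}|\le |G|/k .
\end{equation}
By Jordan's theorem, a proper subgroup of a finite group misses some class. A
subgroup that meets every class in $\Gamma$ therefore surjects onto $\Gb$. It is
then normal, contains $\Gamma$, and equals $G$.

A \emph{tuple} will mean a sequence $(g_1,\dots,g_b)$ that generates $G$ and has
central product. Balanced tuples have no central entries, but some auxiliary
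tuples will. The braid group acts by the moves
$(g_j,g_{j+1})\mapsto(g_jg_{j+1}g_j^{-1},g_j)$.

\subsection{Braid orbits}

Let $U$ be the group with generators $[g]$, for $g\in\Gamma$, and relations
$[g][h][g]^{-1}=[ghg^{-1}]$. It maps onto $G$, and an element whose image lies in
$Z$ is central in $U$. Its abelianization is free on the classes in $\Gamma$, and
we call the image of $u$ there the \emph{multidegree} of $u$. Put $[g]=1$ for
$g\in Z$. The \emph{invariant} of a sequence is $[g_1]\cdots[g_b]$. We use the
theorem of Conway--Parker and Fried--V\"olklein \cite{FV} in the form due to
Ellenberg, Venkatesh and Westerland.

\begin{thm}[{\cite[Thm.~3.1]{Wo}}]\label{thm:CP}
There is an $m_0=m_0(G)$ such that, if all $n_c\ge m_0$, the invariant is a
bijection from the braid orbits of generating sequences in $\Gamma$ of type
$(n_c)$ to the elements of $U$ of multidegree $(n_c)$.
\end{thm}

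\begin{lm}\label{lm:equi}
Consider a braid orbit of tuples in which every class in $\Gamma$ occurs at least
$m$ times.
\begin{enumerate}
\item For large $m$, the braids fixing a tuple induce every permutation of the
indices that preserves the classes of the entries.
\item Among the tuples of the orbit whose entries lie in a given ordered list of
classes $c_1,\dots,c_b$, the distribution of $(g_1,g_2)$ tends to the uniform
distribution on $c_1\times c_2$ as $m\to\infty$, uniformly in the orbit.
\end{enumerate}
\end{lm}

\begin{proof}
Central entries can be ignored. For (1), bring two entries of the same class to
the first two places. By Theorem~\ref{thm:CP}, the other entries can be braided
so that any chosen $h\in\Gamma$ is in the third place. A full twist of the second
and third places then conjugates $g_2$ by $h$. Repeating this, we make $g_2=g_1$.
The half twist of the first two places now fixes the tuple, which gives the
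desired transposition.

For (2), the elements $[g]^{|G|}$ are central and depend only on the class of
$g$. They generate a subgroup of finite index that injects into the
abelianization of $U$. Let $\overline U$ be the quotient. In each irreducible
representation of $\overline U$ of dimension greater than one, some $[g]$ is not
scalar, so the average of its class is a scalar of modulus less than one. By
Fourier inversion, the invariant of a random element of $c_3\times\dots\times c_b$
becomes equidistributed among the elements of its multidegree. By
Theorem~\ref{thm:CP}, the number of completions of $(g_1,g_2)$ to a tuple of the
orbit is thus asymptotically independent of $(g_1,g_2)$.
\end{proof}

Fix an integer $M\ge4$. We call a class $c\subset\Gamma$ \emph{dense} if
$|c|\ge|G|/M$, and \emph{sparse} otherwise. There are at most $M$ dense classes.

\begin{lm}\label{lm:return}
There is an integer $r\ge1$, depending only on $M$, such that for every $x$ in a
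dense class $c$ we have $x^{r+1}=1$, and $x^2y_1\cdots y_r\in c$ with probability
at least $1/(2M)$ for independent uniform $y_j\in c$.
\end{lm}

\begin{proof}
Take $r\equiv-1 \pmod{M!}$. The probability equals
\[
\frac{|c|}{|G|}\sum_\chi \chi(x^2)\,\overline{\chi(x)}
\left(\frac{\chi(x)}{\chi(1)}\right)^{r},
\qquad\text{where}\quad \sum_\chi|\chi(x)|^2=|Z(x)|\le M .
\]
If $x$ acts as a scalar, the term is $\chi(1)^2$. Otherwise
$|\chi(x)|/\chi(1)\le\tau$ for some $\tau<1$ depending only on $M$: either
$\chi(1)\ge2\sqrt M$, or there are finitely many possible lists of eigenvalues.
These terms contribute at most $M\tau^{r-1}$ in absolute value, which is less than
$1/2$ for large $r$.
\end{proof}

\subsection{Systems of charges}

Fix a balanced type, and let $\nu$ be the measure on $\Gamma$ that gives each
element of $c$ the mass $n_c/|c|$.

\begin{df}
A \emph{system of charges} is a map $g\mapsto v_g$ from $\Gamma$ to a real
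orthogonal representation of $\Gb$, equivariant for conjugation, such that
$\sum_g\nu(g)v_g=0$. It is \emph{nonnegative} if $\ip{v_g}{v_h}\ge0$ whenever $g$
and $h$ commute.
\end{df}

\begin{prop}\label{prop:charges}
Let $0<\eta\le1$. There are nonnegative systems of charges as follows.
\begin{enumerate}
\item For each sparse class $c$, a system $v^c$ with
$1+\eta^2/2\le|v^c_x|^2\le1+\eta^2$ for $x\in c$. It has a $G$-invariant
coordinate that equals $1$ on $c$ and lies in $[-16/M,0]$ elsewhere. For each $g$,
\[
\sum_{c\not\ni g}|v^c_g|^2\le \frac{1280}{\eta^2M}.
\]
\item If $|G|$ is large in terms of $M$, a system $v'$, with norms bounded in
terms of $M$, such that $\ip{v'_g}{v'_h}\ge1/2$ whenever $g$ and $h$ commute and
$g$ lies in a dense class.
\item A system $v''$, with norms bounded in terms of $G$, such that
$\ip{v''_g}{v''_h}\ge1$ whenever $g$ and $h$ commute.
\end{enumerate}
\end{prop}

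\begin{proof}
Let $\Omega$ and $\Delta$ be disjoint nonempty unions of classes in $\Gamma$, and
put $\beta=\nu(\Omega)/\nu(\Delta)\le4|\Omega|/|\Delta|$. For $x$ in a class
$c\subset\Omega$, let $\epsilon_x=e_x-|c|^{-1}\sum_{y\in c}e_y\in\RR[\Omega]$.
Define a system of charges in $\RR\oplus\RR[\Omega]$ by
\begin{equation}\label{eq:template}
v_x=(1,\eta\epsilon_x)\quad(x\in\Omega),\qquad
v_g=\beta\Bigl(-1,\ \frac2\eta\sum_{x\in\Omega\cap Z(g)}\epsilon_x\Bigr)
\quad(g\in\Delta),
\end{equation}
and by zero elsewhere. Then $\ip{v_x}{v_y}\ge1/2$ for all $x,y\in\Omega$. For
$g,h\in\Delta$, and $x\in c\subset\Omega$ commuting with $g$, we have
\begin{align}
\ip{v_x}{v_g}&=\beta\bigl(1-2f_c(g)/|c|\bigr),\label{eq:xg}\\
\ip{v_g}{v_h}&=\beta^2\Bigl(1+\frac4{\eta^2}\sum_{c\subset\Omega}
\Bigl(|c\cap Z(g)\cap Z(h)|-\frac{f_c(g)f_c(h)}{|c|}\Bigr)\Bigr).\label{eq:gh}
\end{align}

For (1), take $\Omega=c$ and $\Delta=\{g\notin c:f_c(g)\le1\}$. By
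\eqref{eq:markov}, $|\Delta|\ge|G|/4$, so $\beta\le16|c|/|G|\le16/M$. The
expression \eqref{eq:xg} is nonnegative. If $g$ and $h$ commute and
$f_c(g)=f_c(h)=1$, then $h$ centralizes the unique element of $c\cap Z(g)$, so
\eqref{eq:gh} is nonnegative for commuting pairs. Finally
$|v_g|^2\le5\beta^2/\eta^2$ on $\Delta$, and the sum of $\beta^2$ over the sparse
classes is at most $256/M$.

For (2), consider the pairs $(c,c')$ in which $c$ is dense and
$c'\subset\Gamma$ contains an element commuting with an element of $c$. There are
at most $M^2$ of them. For each, use \eqref{eq:template} with $\eta=1$ and
$\Omega=c\cup c'$. By \eqref{eq:xg} and \eqref{eq:gh}, the system is nonnegative
if $8f_c^2\le|c|$ and $8f_{c'}^2\le|c'|$ on $\Delta$. Put $k=8\cdot24^2$.

If $|c'|\ge k$, let $\Delta$ consist of the $g\notin\Omega$ with
$f_c(g),f_{c'}(g)\le24$. Two distinct classes in $\Gamma$ cannot both have size
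$|G|/2$, so $|\Omega|\le\frac56|G|$, and \eqref{eq:markov} gives
$|\Delta|\ge|G|/12$. If $|c'|<k$, the set where $f_{c'}=0$ is disjoint from
$\Omega$. It is a nonempty union of cosets of the kernel of the action on $c'$, so
it has at least $|G|/k!$ elements. Let $\Delta$ be its subset where
$f_c\le2\cdot k!$. Then $|\Delta|\ge|G|/(2\cdot k!)$. In both cases the norms are
bounded by an absolute constant, and $8f_c^2\le|c|$ on $\Delta$ once $|G|$ is
large. Let $v'$ be the direct sum of these systems.

For (3), define in $\RR[\Gamma]$
\[
v''_g=\sum_{x\notin Z(g)}e_x-\frac{\nu(G\setminus Z(g))}{\nu(g)}\,e_g .
\]
This is a system of charges. If $g$ and $h$ commute, then $\ip{v''_g}{v''_h}$ is at
least the number of elements outside $Z(g)\cup Z(h)$. That number is positive,
since a group is not the union of two proper subgroups.
\end{proof}

\section{Divisor classes on Hurwitz varieties}\label{sec:div}

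\subsection{Hurwitz varieties and their boundary}

Because the product of a tuple is central, the braid action on tuples modulo
conjugation factors through the mapping class group of the $b$-pointed sphere. An
orbit defines a Hurwitz variety $H$, finite over $M_{0,b}/S_b$. From now on every
class in $\Gamma$ is assumed to occur many times. Numbering the points of each
class gives a finite \'etale cover $Y\to M_{0,b}$ with $H=Y/S$, where
$S=\prod_cS_{n_c}$. By Lemma~\ref{lm:equi}, $Y$ is connected. Let $\Yb$ be the
normalization of $\Mb_{0,b}$ in $Y$. Classes pulled back from $\Mb_{0,b}$ keep
their names, and \emph{effective} means $\QQ$-linearly equivalent to an effective
$\QQ$-divisor.

We index the boundary divisors $B_I$ of $\Mb_{0,b}$ by the smaller side, so that
$2\le i=|I|\le b/2$. We need the following standard facts \cite{ACG}. The
cotangent classes $\psi_j$ are nef, and
\begin{equation}\label{eq:psi}
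\psi_j=\sum_{I\ni j}\frac{(b-i)(b-i-1)}{(b-1)(b-2)}B_I
+\sum_{I\not\ni j}\frac{i(i-1)}{(b-1)(b-2)}B_I .
\end{equation}
The log canonical class
\begin{equation}\label{eq:kappa}
\kappa=K_{\Mb_{0,b}}+\sum_IB_I=\sum_j\psi_j-\sum_IB_I
=\sum_I\Bigl(\frac{i(b-i)}{b-1}-1\Bigr)B_I
\end{equation}
is ample. With $d=b-3$, we have on $\Mb_{0,b}$
\begin{equation}\label{eq:top}
\frac1{d!}\Bigl(\sum_ja_j\psi_j\Bigr)^d
=d!\sum_{d_1+\dots+d_b=d}\ \prod_j\frac{a_j^{d_j}}{(d_j!)^2}.
\end{equation}

By Abhyankar's lemma, $\Yb$ is locally a quotient of a Kummer cover of
$\Mb_{0,b}$. Hence it is $\QQ$-factorial, and the components over one $B_I$ are
normal and disjoint. For such a component $e$, write $I_e=I$ and $i_e=|I|$, and let
$B_e$ be the part of the pullback of $B_I$ supported on $e$. Near a general point
of $e$, choose the loops so that those around the points of $I_e$ are consecutive
and lie in a disc bounded by the vanishing cycle. We call the resulting $g_j$, for
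$j\in I_e$, the \emph{entries} of $e$. They are defined up to braiding and
conjugation.

If $i_e=2$, replacing the two entries by their product gives a finite surjection
from $e$ to a space $\Yb'$ with $b-1$ points. We call this \emph{merging} the two
points. The restriction $B_e|_e$ is the pullback of $-\psi_p$, where $p$ is the new
point. The classes $\psi_j$ restrict to zero for $j\in I_e$, and to $\psi_j$
otherwise.

\subsection{Ramification divisors and the Hodge index theorem}

Let $v$ be a system of charges for a balanced type, and write $v_j=v_{g_j}$. Let
$P_e$ be the orthogonal projection onto the vectors fixed by all entries of $e$.

\begin{prop}\label{prop:hodge}
The following $S$-invariant class on $\Yb$ is pseudo-effective:
\[
D(v)=\frac12\sum_j|v_j|^2\psi_j
-\frac12\sum_{i_e<b/2}\Bigl|P_e\sum_{j\in I_e}v_j\Bigr|^2B_e .
\]
\end{prop}

\begin{proof}
By \cite{BDPP}, a class is pseudo-effective if it has nonnegative degree on the
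general member of every covering family of curves. So let $B\to\Yb$ be a complete
curve meeting $Y$. After a finite base change we have a stable pointed family
$C\to B$ and an admissible $\Gb$-cover $q\colon X\to C$ \cite{ACV}, in which the
preimage of the marked points is a disjoint union of sections $s$. Each $s$ has a
monodromy $g(s)\in\Gamma$, depending equivariantly on $s$, and a ramification index
$o_s$. If $s$ lies over the $j$th point, then $s^2=-\deg\psi_j/o_s$
\cite[\S3.2]{JK}.

Consider the vector-valued divisor $R=\sum_so_sv_{g(s)}\,s$, and pair coefficients
by the inner product. Since $\sum\nu(g)v_g=0$, it has degree zero on the fibers.
Also
\[
R^2=-|\Gb|\sum_j|v_j|^2\deg\psi_j .
\]

Take a node of a fiber of $C$, with local equation $xy=t^w$, corresponding to a
component $e$ with $i_e<b/2$. Let $C'$ be its side containing $I_e$. For a
connected component $X'$ of $q^{-1}(C')$ with stabilizer $L$, let $F$ be the part
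of $q^*(wC')$ supported on $X'$. The group $L$ is generated by the images of the
entries of $e$, read on $X'$. With $p_F=P_e\sum_{j\in I_e}v_j$, we find
\[
F^2=-w|L|,\qquad R\cdot F=w|L|\,p_F .
\]
There are $|\Gb|/|L|$ such components. The sides $C'$ of different nodes are
nested or disjoint, and $wC'$ is principal near any side properly contained in
$C'$. So distinct divisors $F$ are orthogonal. By the Hodge index theorem,
\[
0\ge\Bigl(R+\sum_Fp_FF\Bigr)^2=R^2+\sum_Fw|L|\,|p_F|^2=-2|\Gb|\deg_BD(v).\qedhere
\]
\end{proof}

\subsection{A criterion for general type}

Put $C_0=20\cdot28\cdot118$.

\begin{prop}\label{prop:criterion}
Let the type be balanced, with $b$ large in terms of $G$. Suppose that
$\kappa=D+\sum_e\gamma_eB_e$ on $\Yb$, where both terms are $S$-invariant, $D$ is
pseudo-effective, and
\begin{enumerate}
\item[(a)] $\gamma_e\ge i_e/20$ for all $e$;
\item[(b)] $\gamma_e>\frac23(i_e-1)$ if $i_e\le C_0$;
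\item[(c)] $\gamma_e>1$ if $i_e=2$ and the entries commute;
\item[(d)] $\gamma_e>2$ if $i_e\in\{2,3\}$ and the entries are all equal.
\end{enumerate}
Then $H$ is of general type.
\end{prop}

\begin{proof}
Let $\Ht\to\Yb/S$ be a resolution. For a prime divisor $E\subset\Ht$, extend
$\ord_E$ to a $\QQ$-valued valuation $\ord$ of the function field of $Y$. Put
$w_e=\ord(B_e)$. Let $a\ge0$ be the log discrepancy of this valuation with respect
to the pair $(\Mb_{0,b},\sum B_I)$. The ramification formula gives
\[
K_{\Ht}=\kappa+\sum_E(a-1)E=D+\sum_E(\Sigma_E-1)E,\qquad
\Sigma_E=a+\sum_ew_e\gamma_e .
\]
The boundary is big by \eqref{eq:kappa}. It therefore suffices to show that
$\Sigma_E\ge1$ always, with strict inequality when some $w_e>0$. Assume
$\Sigma_E\le1$. In particular $a\le1$.

\emph{Ages.} Let $\sigma\in S$ be the generator of inertia that multiplies the
leading term of a function $f$ by $\exp(2\pi\sqrt{-1}\ord f)$. It acts on the stable
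curve $C$ at a general point of the center of $\ord$ in $\Mb_{0,b}$. Choose local
coordinates consisting of smoothing parameters $u$ for the nodes and
eigenfunctions $y$ of $\sigma$ along the stratum. The generator
$\bigwedge du/u\wedge\bigwedge dy$ of $\kappa$ is $\prod y$ times a wedge of
logarithmic differentials, so $a\ge\sum\ord y$. Consequently the age of $\sigma^n$
along the stratum is at most $na$. Here the age is the sum of the arguments of the
eigenvalues, normalized to lie in $[0,1)$.

Suppose that $\sigma^n$ preserves a component with $k$ special points and rotates it
with order $q\ge2$. Then $q\le k$. The tangent space to the moduli of this component
is the sum of the tangent lines at the special points, modulo $\mathfrak{sl}_2$. Each
free orbit contributes age $(q-1)/2\ge q/4$, at most two points are fixed, and
$\mathfrak{sl}_2$ has age $1$. Thus
\begin{equation}\label{eq:age}
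q\le k\le 4na+6\le4n+6 .
\end{equation}

\emph{Few points collide.} There are one or two components of $C$ at which every
attached branch carries at most $b/2$ marked points. Let $P$ be one, so that
$\sigma^2$ preserves $P$. By \eqref{eq:age}, some $\sigma^n$ with $n\le28$ acts
trivially on $P$. It rotates each adjacent component with order $q\le118$, and the
smoothing parameter of the connecting node then satisfies $nqw_e\in\ZZ$. So
$w_e\ge1/(28\cdot118)$ at these nodes. By (a), at most $C_0$ marked points lie off
$P$. As $b$ is large, $\sigma$ preserves $P$, and by \eqref{eq:age} it acts
trivially on $P$.

Send three marked points of $P$ to $0,1,\infty$, and let $z_j$ be the coordinates of
the others. The valuation has a center $W$ in this $\mathbb A^{b-3}$, and its log
discrepancy there is
\[
A=a+\sum_ew_e(i_e-1).
\]
Since $\sigma$ preserves $\bigwedge dz_j$ up to sign, $A\in\frac12\ZZ$. If
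$A\ge\frac32$, then (b) gives $\Sigma_E>1$. So $A\le1$.

\emph{The remaining cases.} Use linear eigencoordinates for $\sigma$, together with
invariant local equations for $W$ in the fixed space of $\sigma$. This gives
\[
A\ge\frac12\sum_{\text{cycles of }\sigma}(\text{length}-1)
+\operatorname{codim}(W,\operatorname{Fix}\sigma).
\]
Only the following can occur.
\begin{enumerate}
\item $\sigma=1$, and $W$ is a divisor. If $W$ is not a diagonal, then all $w_e$
vanish and $\Sigma_E=1$. Otherwise one pair collides, with $w_e=1$.
\item $\sigma$ is a product of one or two disjoint transpositions. Exactly these
pairs collide, each with $w_e=\frac12$.
\item $\sigma$ is a $3$-cycle. Exactly these three points collide, with
$w_e=\frac13$ and $A=1$.
\end{enumerate}
A small loop around $E$ gives a braid that fixes the tuple up to conjugation by some
element of $G$. It leaves the entries at the noncolliding points unchanged. These
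meet every class in $\Gamma$, so they generate $G$, and the conjugating element is
central. Thus the braid fixes the tuple.

In case (1) the braid is a full twist, so the two entries commute, and (c) gives
$\Sigma_E>1$. In case (2) it is a half twist on each pair, and in case (3) it is the
rotation of three points through one third of a turn. In both cases the colliding
entries are equal, and (d) gives $\Sigma_E>1$.
\end{proof}

\section{The Kodaira dimension of balanced Hurwitz varieties}\label{sec:main}

We first construct the divisors needed for the dense classes. We then state the
Main Theorem with its consequences, and finally prove it.

\subsection{Contribution from the dense classes}

Fix a dense class $c$. Let $J$ be a set of points of class $c$, which we call
\emph{light}. Let $\delta_J$ be the sum of those $B_e$ for which $I_e$ is a pair of
light points with equal entries. The cover is unramified along these components,
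so $\delta_J$ is reduced. When $J$ contains all points of class $c$ we write
$\delta_c$ for $\delta_J$ and $\psi_c$ for $\sum_{j\in J}\psi_j$.

\begin{prop}\label{prop:dense}
Let $T$ be a positive integer, and suppose that $|G|$ is large in terms of $M$ and
$T$. Then $\psi_c-T\delta_c$ is effective on every $\Yb$ of balanced type with $b$
sufficiently large.
\end{prop}

We shall work with classes
\begin{equation}\label{eq:weighted}
L=\sum_ja_j\psi_j-t\delta_J,\qquad a_j,t\ge0,
\end{equation}
and call $a_j$ the \emph{weight} of the $j$th point. If $i_e=2$, then
$(L-\mu B_e)|_e$ is the pullback of a class of the same form on the merged space
$\Yb'$. The other points keep their weights, $J$ is replaced by $J\setminus I_e$, and
the new point is not light. Its weight is $\mu+t$ if $e$ is a component of
$\delta_J$, and $\mu$ otherwise.

\begin{lm}\label{lm:merge}
Suppose that the class \eqref{eq:weighted} is effective, and let $\bar a$ be the
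average weight. Let $p\notin J$, and let $\mathcal E$ be a set of components lying
over divisors $B_{\{p,j\}}$. Let $\rho_j$ be the proportion of the sheets near
$B_{\{p,j\}}$ that belong to members of $\mathcal E$, and suppose that
$\sum_j\rho_j\ge\rho b>0$. Then, for some $e\in\mathcal E$, merging along $e$ gives
an effective class of the form \eqref{eq:weighted}, with the same $t$, in which the
new point has weight at most $(a_p+\bar a)/\rho$.
\end{lm}

\begin{proof}
Choose an effective divisor in the class $L$, and subtract the largest multiple
$\mu\sum_{\mathcal E}B_e$ that leaves it effective. Intersect with the preimage of a
general fiber of the map forgetting $p$, and divide by the degree of $Y$. On this
curve $\psi_p$ has degree $b-3$, the other $\psi_j$ have degree $1$, and $\delta_J$
has degree $0$. Hence $\mu\rho b\le a_pb+\bar ab$. The remaining divisor does not
contain some $e\in\mathcal E$, and we restrict to $e$. The other members of
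$\mathcal E$ are disjoint from $e$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dense}]
We add points, find a divisor after an unknown number of collisions, and then merge
points until we reach the given $\Yb$.

Let $n=n_c$, so that $n\ge b/(2M)$. Let $x\in c$, and take $r$ from
Lemma~\ref{lm:return}. Put
\[
\rho=2^{-r-5}M^{-2},\qquad C_1=(2/\rho)^r,\qquad T_0=4T,\qquad
N=\lfloor n/(C_1T_0)\rfloor .
\]
Enlarge the type by $(r+1)N$ points of class $c$, and by a \emph{block} of $m_0|G|$
points from every class in $\Gamma$. There are tuples of the enlarged type with the
same product as those of $\Yb$, and we consider only tuples with that product. Their
length $b'$ is at most $2b$. In all the spaces below, each class in $\Gamma$ occurs a
number of times comparable to $b$, so Lemma~\ref{lm:equi} applies.

\emph{Step 1: counting sections.} Declare all points of class $c$ light. For
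$0\le s\le N$, consider the type obtained by replacing $s$ pairs of light points with
$s$ points in the class of $x^2$. Call the latter \emph{heavy}, and put
\[
L_s=\sum_{j\text{ light}}\psi_j+T_0\sum_{j\text{ heavy}}\psi_j .
\]
We claim that $L_s-T_0\delta_J$ is big on some space of this type, for some $s<N$.

Let $d=b'-3$. Let $V_s(t)$ be the maximum, over the spaces of the $s$th type, of
$\vol(L_s-t\delta_J)$ divided by $(d-s)!$ and by the degree over $\Mb_{0,b'-s}$. The
derivative of the volume in the direction of a prime divisor is the dimension times
the restricted volume \cite{BFJ}, and the restricted volume is at most the volume of
the restriction. Applied on a resolution, this gives
\[
\vol(L_s-t\delta_J)\le\vol(L_s-T_0\delta_J)
+(d-s)\sum_{e\subset\delta_J}\int_t^{T_0}\vol\bigl((L_s-u\delta_J)|_e\bigr)\,du .
\]
In the restriction the new point has weight $u\le T_0$, so the restriction is at most
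the pullback of $L_{s+1}-u\delta_{J\setminus I_e}$. By Lemma~\ref{lm:equi}, over each
pair of light points the components of $\delta_J$ account for at most a fraction
$2/|c|$ of the degree. If the claim fails, we therefore have
\[
V_s(t)\le\frac{b'^2}{|c|}\int_t^{T_0}V_{s+1}(u)\,du\quad(s<N),
\qquad\text{so}\qquad
V_0(0)\le\frac{(T_0b'^2/|c|)^N}{N!}\,V_N(0).
\]
By \eqref{eq:top}, $V_N(0)\le(d-N)!\exp(T_0b')$. There are at least $b'/(4M)$ light
points at the start, so one term of \eqref{eq:top} gives
$V_0(0)\ge d!\,((4M)!)^{-2b'}$. Since $d!/(d-N)!\ge(b'/2)^N$, we obtain
\[
|c|^N\le\frac{(2T_0b')^N}{N!}\exp(T_0b')\,((4M)!)^{2b'}
\le\bigl(\exp(3T_0)\,((4M)!)^2\bigr)^{b'} .
\]
As $b'/N$ is bounded in terms of $M$ and $T$, this bounds $|c|$, and hence $|G|$, in
terms of $M$ and $T$. This proves the claim.

\emph{Step 2: completing the collisions.} We now have an effective class
\eqref{eq:weighted} with $t\ge T_0$, in which the light points have weight $1$, the
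heavy points weight at most $t$, and the others weight $0$. Choose an effective
divisor in it, and increase $t$ by the least multiplicity of a component of
$\delta_J$. Merging along a component of least multiplicity gives a class with the
same properties and one more heavy point. Repeat until there are exactly $N$ heavy
points. From now on $t$ is fixed.

\emph{Step 3: returning to the class $c$.} We merge each heavy point with $r$ light
points in succession, so that it ends in the class $c$. Let $\phi_k(g)$ be the
probability that $gy_{k+1}\cdots y_r\in c$ for independent uniform $y_j\in c$. This is
a class function, and $\phi_0(x^2)\ge1/(2M)$. If $\phi_k(g)\ge2^{-k-1}/M$, then
$\phi_{k+1}(gy)\ge2^{-k-2}/M$ for at least a fraction $2^{-k-2}/M$ of the $y\in c$.

At least $3n/4$ points remain light. By Lemma~\ref{lm:equi}, the collisions with
light points that preserve this lower bound satisfy the hypothesis of
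Lemma~\ref{lm:merge}, with our $\rho$. As long as $\bar a\le t$, the weight after $k$
merges is thus at most $(2/\rho)^kt\le C_1t$. In turn
$\bar a\le1+NC_1t/n\le t$ throughout. After $r$ merges the point lies in $c$, since
$\phi_r$ is the indicator function of $c$. When all heavy points have been treated,
the type is the original one together with the block.

\emph{Step 4: reaching the given component.} Let $u$ be the invariant of $\Yb$, and
$u'$ that of the present space. The element $u'u^{-1}$ has the multidegree of the
block and maps to $1\in G$. By Theorem~\ref{thm:CP}, it equals $[h_1]\cdots[h_l]$ for
a sequence of the type of the block. Start with a point in the class of $h_1$,
removing it from $J$ if necessary. For $k=1,\dots,l-1$, merge the current point with
another along a component whose entries are conjugate to $(h_1\cdots h_k,h_{k+1})$.
This divides the invariant by the central element
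\[
[h_1\cdots h_k]\,[h_{k+1}]\,[h_1\cdots h_{k+1}]^{-1},
\]
and the product of these elements is $u'u^{-1}$. The resulting point has trivial
monodromy. Merge it with a point of class $c$.

We have reached the type and the invariant of $\Yb$, and hence $\Yb$ itself. By
Lemma~\ref{lm:equi}, each of these $l$ merges satisfies the hypothesis of
Lemma~\ref{lm:merge} with a constant depending only on $G$. The last point therefore
has weight $O_G(t)$.

\emph{Step 5: averaging.} Only points of class $c$ have nonzero weight, the total
weight is at most $n+NC_1t+O_G(t)$, and all but $N+O_G(1)$ of the points of class $c$
are light. Averaging over $S$ gives an effective class $a\psi_c-t'\delta_c$ with
\[
a\le\Bigl(\frac2{T_0}+o(1)\Bigr)t,\qquad t'\ge\Bigl(\frac9{16}-o(1)\Bigr)t .
\]
For large $b$ we have $t'\ge Ta$, and the proposition follows.
\end{proof}

\subsection{The Main Theorem and its consequences}

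\begin{thm}[Main Theorem]\label{thm:main}
There is an absolute constant $C$ with the following property. For every nonabelian
finite group $G$ with $|G|>C$ there is a $b_0(G)$ such that every Hurwitz variety for
$G$ of balanced type with $b\ge b_0(G)$ is of general type.
\end{thm}

The proof is given in Section~\ref{sec:proof}.

\begin{crl}\label{cor:main}
Let $G$ be nonabelian with $|G|>C$. As $b\to\infty$, all but an exponentially small
proportion of the $G$-covers with $b$ given branch points lie on a component of
$\mathcal H_b(G)$ that dominates a positive-dimensional variety of general type, with
rational general fiber. Such a component is not rationally connected. If $Z=1$, it is
of general type.
\end{crl}

\begin{proof}
The proportion of sequences in $(G\setminus\{1\})^b$ that satisfy \eqref{eq:RET}
tends to $1/|G|$. Outside an exponentially small proportion of sequences, the
noncentral entries number at least $b/2$ and have balanced type. Forgetting the
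points with central monodromy maps the corresponding component dominantly to a
balanced Hurwitz variety. The general fiber is open in a product of symmetric powers
of $\PP^1$.
\end{proof}

\begin{rem}
Under the Bombieri--Lang conjecture, it follows that the covers defined over a fixed
number field are not Zariski dense in any of these components.
\end{rem}

\begin{rem}\label{rem:S3}
The group $S_3$ is an exception. A cover with $2g+2$ transpositions and $k$
three-cycles is given by a hyperelliptic curve of genus $g$ with involution $\iota$,
an effective divisor $F$ of degree $k$, and a cube root of $\mathcal O(F-\iota F)$. For
the generic cover $k$ is about $4g/3$. Then $F$ moves in a linear system, and the
component is uniruled.
\end{rem}

\subsection{Proof of the Main Theorem}\label{sec:proof}

We choose constants in the following order. Put $\eta=1/(100C_0)$. Choose $M$ with
\[
\frac{1280}{\eta^2M}\le\eta,\qquad \frac{16C_0^2}{M}\le\frac1{100}.
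\]
Let $v^c$, $v'$ and $v''$ be as in Proposition~\ref{prop:charges}. Choose
$0<\theta\le\eta$ with $\theta|v'_g|^2\le\eta$ for all $g$, and an integer
$T\ge16/\theta$. All these constants are absolute. Take $C$ so large that
Propositions \ref{prop:charges}(2) and \ref{prop:dense} apply when $|G|>C$. Finally,
choose $\theta'>0$, depending only on $G$, with $\theta'|v''_g|^2\le\eta$ for all $g$.

For large $b$, Propositions \ref{prop:hodge} and \ref{prop:dense} show that
\[
D=\sum_{c\text{ sparse}}D(v^c)+\theta D(v')+\theta'D(v'')
+\frac2T\sum_{c\text{ dense}}(\psi_c-T\delta_c)
\]
is pseudo-effective. It has the form
\[
D=\frac12\sum_{j\text{ sparse}}\psi_j+\sum_j\alpha_j\psi_j-\sum_em_eB_e,
\qquad 0\le\alpha_j\le3\eta,\quad m_e\ge0 .
\]
Use \eqref{eq:psi} and \eqref{eq:kappa} to write $\kappa-D=\sum\gamma_eB_e$. We verify
the hypotheses of Proposition~\ref{prop:criterion}. The error terms below depend only
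on $G$.

\subsubsection{Collisions of at most $C_0$ points}

Let $i=i_e\le C_0$, and let $k_c$ be the number of entries of $e$ in the class $c$.
Keeping only the invariant coordinate of each $v^c$, we get
\[
m_e\ge\frac12\sum_{c\text{ sparse}}\Bigl(k_c^2-2k_c\cdot\frac{16i}{M}\Bigr)
\ge\frac12\sum_{c\text{ sparse}}k_c-\frac{16i^2}{M}.
\]
Hence
\[
\gamma_e\ge i-1-3\eta i-\frac{16i^2}{M}-O(1/b)\ge i-1-\frac1{20}.
\]
This proves (b), and also (a) for $i=2$.

\subsubsection{Collisions of at least three points}

Let $i=i_e\ge3$, and put $\xi=i(b-i)/(b-1)$. For large $b$ we have
$\xi\ge\max(2.9,\,i/2)$. The coefficients in \eqref{eq:psi} are nonnegative, and their
sum over $j$ is $\xi$. Therefore
\[
\gamma_e\ge\Bigl(\frac12-3\eta\Bigr)\xi-1\ge0.49\,\xi-1\ge\frac\xi7\ge\frac i{14},
\]
which completes the proof of (a).

\subsubsection{Collisions with commuting entries}

Suppose that $i=i_e\in\{2,3\}$ and that the entries commute with one another. Then
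$P_e$ fixes their charges. Put
\[
Q(g,h)=\sum_{c\text{ sparse}}\ip{v^c_g}{v^c_h}
+\theta\ip{v'_g}{v'_h}+\theta'\ip{v''_g}{v''_h}.
\]
Let $k$ be the number of entries lying in dense classes. Let $\varepsilon=1$ if $e$ is
a component of $\delta_c$ for some dense $c$, and $\varepsilon=0$ otherwise. Then
\[
\gamma_e=i-1+\sum_{\{j,l\}\subset I_e}Q(g_j,g_l)-\frac{2k}{T}+2\varepsilon+O(1/b).
\]
All our systems of charges are nonnegative. So for commuting $g$ and $h$ we have
$Q(g,h)\ge\theta'$, and $Q(g,h)\ge\theta/2\ge8/T$ if one of them lies in a dense class.
It follows that $\gamma_e>i-1$ for large $b$. This gives (c), and (d) for $i=3$.

It remains to treat two equal entries $g$. If their class is sparse, then
$Q(g,g)\ge1+\eta^2/2$. If it is dense, then $\varepsilon=1$. In either case
$\gamma_e>2$, so (d) holds. By Proposition~\ref{prop:criterion}, $H$ is of general
type. This proves Theorem~\ref{thm:main}.\qed

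\end{document}
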